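\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\eps}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\lp}{\lessapprox}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\jap}[1]{\langle #1\rangle}

\begin{document}

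\title{Nonlinear echoes that undo Landau damping}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that Landau damping for the Vlasov--Poisson equations on $\T_x\times\R_v$ can be undone completely by an arbitrarily small smooth change of the initial data. Let $f$ be a smooth nonnegative solution whose field decays faster than every power of time. For every sufficiently large $t_\star$ we find a perturbation of $f(0)$, as small as we please in any given Sobolev norm, such that near time $t_\star$ the new solution replays $f$ backwards, reflected in $x$, with an arbitrarily small error in $L^1$. In particular the field returns to its initial size, and data which are even in $x$ recur. Neither smallness nor linear stability is assumed. As a consequence, the lower bound $t_\star^{R-\sigma}$ in Bedrossian's theorem on nonlinear echoes can be replaced by a fixed multiple of the $H^\sigma$ size of the data, for every smooth decaying background and for both signs of the interaction.
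\end{abstract}

\setcounter{tocdepth}{1}
{\small\tableofcontents}

\section{Introduction}
We consider the Vlasov--Poisson equations for a distribution $f(t,x,v)$ on $\T\times\R$, where $\T=\R/2\pi\Z$:
\begin{equation}\label{VP}
\p_tf+v\p_xf+E\p_vf=0,\qquad E=E[f]:=-\p_xW*\rho,\qquad \rho=\int_\R f\,dv .
\end{equation}
Convolution with $W$ is the Fourier multiplier
\[
\widehat W(k)=\pm|k|^{-1-\gamma_0}\quad(k\neq0),\qquad\gamma_0\ge1 .
\]
For $\gamma_0=1$ the two signs describe electrostatic and gravitational forces. Every function $f^0(v)$ is an equilibrium. The question studied here is how large the field of a small smooth perturbation can become again, long after it has been damped. We prove that the whole initial state can come back.

\subsection{Background}
Write $f\circ\cT_t=f(x+tv,v)$. We call $f(t)\circ\cT_t$ the \emph{profile} of $f$ at time $t$. It is constant in time for free transport.

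\subsubsection{Earlier work on Landau damping}
Landau \cite{Landau} found that the field decays for the equations linearized at a Maxwellian. Nonlinear solutions with a decaying field were constructed by Caglioti and Maffei \cite{CM}. Mouhot and Villani \cite{MV} proved that for all small analytic perturbations of a linearly stable equilibrium the field decays and the profile converges. This was extended to Gevrey classes of order less than $3$ in \cite{BMM,GNR1}, and to Gevrey-$3$ by Ionescu, Pausader, Wang and Widmayer \cite{IPWW}. In these theorems the decay is uniform over a ball of initial data. At the other end of the scale, Lin and Zeng \cite{LZ} found undamped travelling waves in every $H^s$ neighborhood of an equilibrium when $s<3/2$.

\subsubsection{Plasma echoes}
Two phase-mixed waves can interact and produce a field at a later time, the plasma echo \cite{GOM,MWGO}. Bedrossian \cite[Theorem 1]{B} used chains of echoes to show that the theorem of Mouhot and Villani does not extend to Sobolev spaces. For $R\ge1$ and $\sigma\gg R$ he constructed perturbations $h=f-f^0$, initially small in $H^\sigma$, such that at some large time $t_\star$ the first Fourier modes of the field and the profile satisfy
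\begin{equation}\label{Bed}
|E_{\pm1}(t_\star)|\gtrsim t_\star^{R-\sigma},\qquad \norm{h(t_\star)\circ\cT_{t_\star}}_{H^{\sigma-R+z}}\gtrsim t_\star^z\quad(z\ge0).
\end{equation}
His background is a small multiple of $(1+v^2)^{-1}$, and in the electrostatic case it tends to zero with the perturbation.

Zillinger \cite{Zil} identified Gevrey-$3$ as the threshold for the equations linearized at a phase-mixing wave. Grenier, Nguyen and Rodnianski \cite{GNR2} constructed damped solutions with many echoes near stable equilibria. Recently Luo \cite{Luo} obtained infinitely many echo cascades near a fixed stable electrostatic equilibrium, from data in Gevrey-$3$ with a small radius. The profile of that solution diverges in $H^{1000}$, but it converges in $H^{18}$ and the field decays. Zhao and Zi \cite{ZZ} proved inflation of high norms for the weakly collisional problem near a Maxwellian. In the nonlinear results just listed, the instability is detected in a norm of high order, and the lower bounds for the field tend to zero with the time of the echo.

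\subsection{Main results}
Fix $m>1$. For $r\in\mathbb N$ let
\[
\norm f_r=\max_{i+j\le r}\ \sup_{x,v}\ \jap v^m|\p_x^i\p_v^jf|,
\]
and let $\cB$ be the Fr\'echet space of functions for which all these norms are finite. A solution of \eqref{VP} is \emph{rapidly damped} if $\norm{E(t)}_{C^r}=O(t^{-r})$ as $t\to+\infty$, for every $r$. Let $\cR$ denote the reflection $x\mapsto-x$. If $f(t)$ solves \eqref{VP}, then so does $\cR f(-t)$, with field $-\cR E(-t)$.

\begin{theorem}[Reversal of Landau damping]\label{thm:main}
Let $f\not\equiv0$ be a nonnegative, rapidly damped solution of \eqref{VP} with $f(0)\in\cB$ and $v\p_vf(0)\in\cB$. Let $r\in\mathbb N$, $\eps>0$ and $s_0>0$. Then for every sufficiently large $t_\star$ there is a real analytic $h\in\cB$ with
\[
\norm h_r\le\eps,\qquad \iint h\,dx\,dv=0,\qquad f(0)+h>0,
\]
such that the solution $f^\star$ of \eqref{VP} with $f^\star(0)=f(0)+h$ satisfies
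\begin{equation}\label{rev}
\sup_{|s|\le s_0}\norm{f^\star(t_\star+s)-\cR f(-s)}_{L^1(\T\times\R)}\le\eps .
\end{equation}
\end{theorem}

Near an equilibrium we obtain the following form of \eqref{Bed}.

\begin{theorem}[Echoes as large as the data]\label{thm:echo}
Let $m>3/2$, and let $f^0(v)\ge0$ satisfy $f^0\not\equiv0$ and $f^0,v\p_vf^0\in\cB$. For every $\sigma\ge0$ there are $c,\eps_0>0$ with the following property. For all $0<\eps\le\eps_0$ and all sufficiently large $t_\star$ (depending on $\eps$), there is a real analytic, mean-zero $h_{in}$ with $f^0+h_{in}>0$ and $\norm{\jap vh_{in}}_{H^\sigma}\le\eps$, such that the solution $f^0+h$ with $h(0)=h_{in}$ satisfies
\[
|E_{\pm1}(t_\star)|\ge c\eps,\qquad \norm{h(t_\star)\circ\cT_{t_\star}}_{H^z}\ge c\eps\,(t_\star/2)^z\quad\text{for all }z\ge0 .
\]
\end{theorem}

\begin{remark}
Since $f^\star$ is bounded by its initial maximum, \eqref{rev} also gives closeness in $L^p$ for every $p<\infty$. It implies $|E^\star(t_\star+s,x)+E(-s,-x)|\le C\eps$ as well. If $f(0)$ is even in $x$, then $f^\star(t_\star)$ is close to $f(0)$ itself. By \cite{MV} this applies to the classical electrostatic datum $(1+\delta\cos x)e^{-v^2/2}$ with $\delta$ small.
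\end{remark}

\begin{remark}
Theorem \ref{thm:echo} covers the Maxwellian and the backgrounds of \cite{B}, of any fixed size and for either sign of $W$. Because $t_\star$ may be taken arbitrarily large, it implies \eqref{Bed}. It replaces the exponent $R-\sigma$ by $0$, which is optimal, as the field is bounded by a multiple of the conserved mass.
\end{remark}

\begin{remark}
The norm $\norm h_r$ in Theorem \ref{thm:main} cannot be replaced by the Gevrey-$3$ norm of \cite{IPWW}, in which the damping is uniform on small balls. We do not know whether it can be replaced by a Gevrey norm of every order larger than $3$.
\end{remark}

\begin{remark}
We do not construct a single small solution whose field fails to decay. The revived field scatters a remainder which is small in $L^1$ but highly oscillatory, and we do not control the solution long after $t_\star$. Theorem \ref{thm:main} does give an alternative. Suppose that rapidly damped data are dense in an open subset $\mathcal U$ of the nonnegative Schwartz functions. The set of data for which $\norm{f(t)-\cR f(0)}_{L^1}<1/n$ at some $t\ge n$ is open. It is dense in $\mathcal U$ by Theorem \ref{thm:main}, since $m$ is arbitrary and \eqref{L1} below allows us to cut $h$ off at very large velocities. The condition $E(0)\ne0$ is also open and dense. By Baire's theorem, the field of a generic datum in $\mathcal U$ then does not decay.
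\end{remark}

The proof is outlined in \S\ref{sec:outline}. As in \cite{B}, a small seed is amplified by echo chains along a phase-mixed wave, and the data are found by solving backwards from a later time. Here the chains build a field pulse that acts as a lens on the wave itself. Waves whose field vanishes after a finite time appear in \cite{Zil}, and expansions over a lattice of frequencies in \cite{GNR2}. Refocusing by a short external pulse is a familiar idea in physics; see \cite{GOM,Reck}. Our pulse has the spatial shape of the force in one of the integrable maps of Suris \cite{Suris}, though integrability is not used. The passage to an exact solution combines the duality method of control theory \cite{Lions} with an energy identity of the type introduced by Mukhometov and Pestov in integral geometry; see \cite{PS}.

\subsubsection*{Notation and standard facts}
We write $u_k=\frac1{2\pi}\int_\T ue^{-ikx}dx$ and $\hat f(k,\eta)=\int_\R f_k(v)e^{-i\eta v}dv$, and use the same hat for functions of $v$ alone. The cutoff $\chi\in C_c^\infty(-2,2)$ is even, nonincreasing on $\R_+$, and equal to $1$ on $[-1,1]$. We fix a function $\omega(v)\in\cB$ with $\omega\ge c\jap v^{-m}$ and $\hat\omega=0$ outside $(-1,1)$. It is obtained by convolving $\jap v^{-m}$ with a nonnegative band-limited Schwartz function.

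The operator $\cE\rho=-\p_xW*\rho$ is bounded from $L^1$ to $C^0$, from $C^j$ to $C^{j+1}$ and from $H^j$ to $H^{j+1}$, because $\p_x^2W$ is a finite measure. Hence \eqref{VP} is globally well posed in $\cB$ in both time directions, and on bounded time intervals the solution depends continuously on the data in $\cB$. Subtracting the equations for two solutions gives
\begin{equation}\label{L1}
\norm{(f-\tilde f)(t)}_{L^1}\le\norm{(f-\tilde f)(t')}_{L^1}\exp\Big(C\Big|\int_{t'}^t\|\p_v\tilde f(\tau)\|_{L^1}d\tau\Big|\Big).
\end{equation}
Only one of the two solutions is differentiated on the right.

\section{Outline}\label{sec:outline}
Once the field has decayed, the solution is close to $F(x-tv,v)$ for some profile $F$. Suppose that at a late time $T$ the particle at position $y$ receives the velocity kick $\kappa(y)/T$. A particle with label $z=x-tv$ is at $y=z+Tv$ at time $T$, and at $-z+2y+\kappa(y)$ at time $2T$. If $\kappa(y)=-2y$ modulo $2\pi$, the profile is refocused and reflected at time $2T$, by a field of size only $1/T$.

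This sawtooth is discontinuous. A careless smoothing of it creates echoes of size $1$ between $T$ and $2T$, which destroy the refocusing. We therefore use the special kick
\begin{equation}\label{kick}
\kappa(y,v)=4\sum_{k\ge1}\frac{a(v)^k}{k}\sin ky,\qquad \Theta:=2y+\kappa,\qquad e^{i\Theta}=B(e^{iy}),\quad B(X)=\Big(\frac{X-a}{1-aX}\Big)^2 ,
\end{equation}
where
\begin{equation}\label{a}
a\text{ is a real Schwartz function},\qquad \sup|a|<1,\qquad \operatorname{supp}\hat a\subset[-\tfrac12,\tfrac12].
\end{equation}
The Blaschke product $B$ is holomorphic in the unit disc, and this removes all the intermediate echoes at leading order. Since $B(0)=a^2$, we have
\begin{equation}\label{B1}
\frac1{2\pi}\int_\T|e^{i\Theta}-1|^2dy=2(1-a^2),
\end{equation}
so the refocusing becomes perfect as $a\to1$. It remains to make the solution generate this kick by itself, which takes three steps.

\medskip\noindent\textbf{Step 1: Accessing a prepared configuration.}
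We call a solution \emph{prepared} if $f(t,x,v)=F(x-tv,v)$ for $t\ge L$, where $F\in\cB$ is a trigonometric polynomial of degree $N\ge1$ in its first variable and, for some $c>0$,
\begin{equation}\label{prep}
F\ge c\jap v^{-m},\qquad |F_N(v)|\ge c\jap v^{-m},\qquad \hat F(k,\eta)=0\ \text{ if }k\ne0\text{ and }\eta/k\ge L .
\end{equation}
Here $L>0$ is arbitrary. The last condition says that the field of $F(x-tv,v)$ vanishes for $t\ge L$.

\begin{proposition}[Accessibility]\label{prop:prep}
If $f$ is as in Theorem \ref{thm:main}, then $f(0)$ is a limit in $\cB$ of initial data of prepared solutions with the same mass.
\end{proposition}

\noindent\textbf{Step 2: Construction of the approximate solution.}
Our approximate solutions solve the transport equation exactly, and the only error is in the relation $E=E[f]$. Given a real field $E\in C(I;C^\infty(\T))$ with zero spatial mean on $I=[t_0,t_1]$, let
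\[
D=\p_t+v\p_x+E\p_v,
\]
and let $\Phi_{t,t'}$ be the characteristic flow. A family of triples $(I,E,f)$ indexed by $\Lambda\to\infty$ is \emph{tame}, with exponents $(c_j)$, if $Df=0$, $1\le|I|\le\Lambda$, and for every $j$
\[
\sup_{t,t'\in I}\big(\norm{E(t)}_{C^j}+\norm{f(t)}_j+\norm{\nabla\Phi_{t,t'}}_{C^j}\big)=O(\Lambda^{c_j}).
\]
For $\theta\in\{0,1\}$ we say that $(J_\theta)$ holds if, for every characteristic $x(t)$ and every real $q\in H^1(I)$ with $q(t_0)=0$,
\begin{equation}\tag{$J_\theta$}
\Lambda^{-1}\int_I\dot q^2\,dt\le\int_I\big(\dot q^2+\p_xE(t,x(t))\,q^2\big)dt+\theta\,q(t_1)^2 .
\end{equation}
This is a quantitative way to exclude conjugate points.

\begin{proposition}[Approximate reversal]\label{prop:approx}
Let $F,L$ come from a prepared solution, let $a$ satisfy \eqref{a}, and let $r,M\in\mathbb N$. For large $T$ there is a tame family with $\Lambda=2T$ and $I=[L,2T-L-1]$, whose exponents do not depend on $r$ or $M$, such that $(J_1)$ holds, $f(L,x,v)=F(x-Lv,v)$, and
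\begin{gather}
\sup_I\norm{E[f]-E}_{C^r}\le T^{-M},\label{res}\\
\sup_{x,v}\ \jap v^m\big|f(2T-L-1,x,v)-F\big(-x-(L+1)v+\Theta(y,v),v\big)\big|\to0\quad(T\to\infty),\label{final}
\end{gather}
where $y=x-(T-L-1)v$.
\end{proposition}

\noindent\textbf{Step 3: Shadowing of the approximate solution.}
Echo chains can amplify errors faster than any power of $T$, so we do not expect the approximate solution to be stable. Instead we correct its data.

\begin{proposition}[Shadowing]\label{prop:shadow}
Let $(I,E,f)$ be a tame family satisfying $(J_\theta)$, and let $r\ge2$. There is $C$, depending only on $r,m,W$ and the exponents, such that the following holds for large $\Lambda$. If
\[
\delta:=\sup_I\norm{E[f]-E}_{C^{r+1}}\le\Lambda^{-C},
\]
then there is a real Schwartz function $g$ with zero integral such that the solution $f^\star$ of \eqref{VP} with $f^\star(t_1)=f(t_1)+g$ satisfies
\[
\sup_I\norm{f^\star-f}_r\le\Lambda^C\delta .
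\]
If $\theta=0$, then in addition $\hat g(k,\eta)=0$ whenever $k\eta\ge0$.
\end{proposition}

Proposition \ref{prop:shadow} is proved first, in \S\ref{sec:shadow}, because the proof of Proposition \ref{prop:prep} in \S\ref{sec:prep} uses it. Proposition \ref{prop:approx} is proved in \S\ref{sec:model} and \S\ref{sec:approx}.

\begin{proposition}\label{prop:end}
Propositions \ref{prop:approx} and \ref{prop:shadow} imply the conclusion of Theorem \ref{thm:main} for every prepared solution. Together with Proposition \ref{prop:prep}, they imply Theorem \ref{thm:main}.
\end{proposition}

\begin{proof}
The second assertion follows from the first and \eqref{L1}. Let $f$ be prepared and put $\tilde f(s)=\cR f(-s)$, so that $\tilde f(-L-1,x,v)=F(-x-(L+1)v,v)$. Let $T=t_\star/2$.

Given $r'\ge2$, apply Proposition \ref{prop:approx} with $r'+1$ derivatives and with $M$ larger than the constant $C$ of Proposition \ref{prop:shadow}. Then apply Proposition \ref{prop:shadow}. We obtain solutions $f^\star$ with the mass of $f$ and with $\norm{f^\star(L)-f(L)}_{r'}\to0$ as $T\to\infty$. If $r'$ and $T$ are large, continuous dependence gives $\norm{f^\star(0)-f(0)}_r\le\eps/2$. By \eqref{prep}, $f^\star\gtrsim\jap v^{-m}$ at time $L$, and hence at time $0$.

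Next, $|F(z+\Theta,v)-F(z,v)|\le C\jap v^{-m}|e^{i\Theta}-1|$. So \eqref{final} and \eqref{B1} give
\[
\limsup_{T\to\infty}\|f^\star(2T-L-1)-\tilde f(-L-1)\|_{L^1}\le C\int_\R\jap v^{-m}(1-a^2)^{1/2}dv,
\]
with $C$ depending only on $F$. Take $a(v)=(1-\nu)a_0(\nu v)$, where $a_0(0)=1$ and $\hat a_0$ is smooth, even, nonnegative and supported in $[-\frac12,\frac12]$. The integral tends to $0$ with $\nu$. Now apply \eqref{L1} to $f^\star(2T+\cdot)$ and $\tilde f$. Its constant depends on neither $\nu$ nor $T$. We get \eqref{rev} with $\eps/2$ by fixing $\nu$ small and then taking $T$ large.

Finally, convolve $h=f^\star(0)-f(0)$ with the heat kernel at a very small time. This makes $h$ real analytic, preserves its integral, and changes it arbitrarily little in $\cB$. Positivity and, by \eqref{L1}, the estimate \eqref{rev} persist.
\end{proof}

\section{Linearized equations and shadowing}\label{sec:shadow}
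Here we prove Proposition \ref{prop:shadow}. We write $A\lp A'$ if $A\le\Lambda^CA'$ for large $\Lambda$, with $C$ depending only on $m$, $W$, the exponents and the norms involved. The flow preserves measure and changes velocities by $\lp1$. Integrating along characteristics, for any $t'\in I$ we get
\begin{equation}\label{transp}
\sup_I\norm{u(t)}\lp\norm{u(t')}+\int_I\norm{Du(t)}dt
\end{equation}
in each of the norms $C^j$, $H^j$, $\norm\cdot_j$, $L^1$, and $L^2$ with a polynomial weight in $v$. Fix $\vartheta\in(0,1)$ with $\vartheta<m-1$. The first lemma is a dual form of velocity averaging \cite{GLPS}.

\begin{lemma}\label{lem:avg}
Let $Du=\Psi(t,x)$, where $\Psi$ has zero spatial mean, and let $u(t')=0$ for some $t'\in I$. Then
\[
\sup_I\norm u_{H^j(\T\times\R)}\lp\norm\Psi_{L^2(I;H^{j+1})},\qquad \sup_I\|\jap v^{\vartheta/2}u\|_{L^2}\lp\norm\Psi_{C^\vartheta(I;H^1)} .
\]
\end{lemma}

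\begin{proof}
For free transport the solution is $u^0_k(t,v)=\int_{t'}^t\Psi_k(\tau)e^{-ikv(t-\tau)}d\tau$. Up to a phase, this is a Fourier transform in $\tau$ evaluated at $kv$. Each derivative in $v$ inserts a factor $-ik(t-\tau)$. Plancherel's theorem gives $\|u^0\|_{H^{j+1}}\lp\norm\Psi_{L^2H^{j+1}}$. A $C^\vartheta$ function on an interval, extended by zero, lies in $H^{\vartheta/2}(\R)$. Hence also $\|\jap v^{\vartheta/2}\p_v^iu^0\|_{L^2}\lp\norm\Psi_{C^\vartheta H^1}$ for $i\le1$. Now apply \eqref{transp} to $D(u-u^0)=-E\p_vu^0$.
\end{proof}

\subsection{The linearized field equation}
Let $\cH$ and $\cX_j$ be the subspaces of $L^2(I\times\T)$ and $C(I;C^j(\T))$ consisting of real functions with zero spatial mean. For $e\in\cH$ and a Schwartz function $g$, solve
\[
Dh=-e\,\p_vf,\qquad h(t_1)=g,
\]
and write $E[h]=\cK e+\cG g$. For $\psi\in\cH$, let $u_\psi$ solve
\[
Du_\psi=\cE^*\psi,\qquad u_\psi(t_0)=0,
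\]
where $\cE^*=-\cE$. Integrating $D(hu_\psi)$ over $I\times\T\times\R$, we find
\[
\cG^*\psi=u_\psi(t_1),\qquad \cK^*\psi=\Big(\int_\R u_\psi\,\p_vf\,dv\Big)_{\ne},
\]
where the subscript $\ne$ means that the spatial mean is removed. By Lemma \ref{lem:avg}, $\norm{\cG^*\psi}_{L^2}\lp\norm\psi_\cH$. By \eqref{transp}, $\norm{\cG g}_{\cX_j}\lp\norm g_j$.

\begin{lemma}\label{lem:smooth}
Both $\cK$ and $\cK^*$ map $\cH$ to $\cX_0$ and $\cX_j$ to $\cX_{j+1}$. Moreover $\cK^*$ maps $\cX_0$ to $C^\vartheta(I;C^0)$. All these operator norms are $\lp1$.
\end{lemma}

\begin{proof}
For $\cK$, use \eqref{transp} in $L^1$ and in $\norm\cdot_j$, followed by the mapping properties of $\cE$. For $\cK^*$, note that $\cE^*$ maps $\cH$ to $L^2H^1\subset L^1C^0$ and $\cX_j$ to $\cX_{j+1}$, and use \eqref{transp} in $C^0$ and $C^{j+1}$. If $\norm\psi_{\cX_0}\le1$, the equations for $u_\psi$ and $f$ give $|\p_t(u_\psi\p_vf)|\lp\jap v^{1-m}$. Thus
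\[
|\cK^*\psi(t)-\cK^*\psi(t')|\lp\int_\R\jap v^{-m}\min(1,\jap v|t-t'|)\,dv\le C|t-t'|^\vartheta .\qedhere
\]
\end{proof}

We now choose the allowed corrections $g$. For $R\ge2$ put $\varsigma(k,\eta)=\chi(k/R)\,(\chi(\eta/R)-\chi(R\eta))$. If $\theta=0$, multiply this symbol by $\mathbf 1_{k\eta<0}$; it remains smooth in $\eta$. For real $\gamma\in L^2(\T\times\R)$ let
\[
\cC\gamma=\varsigma(\nabla)\big(\mathbf 1_{|v|\le R^2}\gamma\big),
\]
where $\varsigma(\nabla)$ is the Fourier multiplier. Then $\cC\gamma$ is a real Schwartz function with zero integral, it has the Fourier support required in Proposition \ref{prop:shadow}, and $\norm{\cC\gamma}_j\le R^{C_j}\norm\gamma_{L^2}$.

\begin{lemma}[Observability]\label{lem:obs}
If $R=\Lambda^{C_1}$ with $C_1$ large enough, then for large $\Lambda$ and all $\psi\in\cH$,
\[
\norm\psi_\cH\le R\big(\norm{\psi-\cK^*\psi}_\cH+\norm{\cC^*\cG^*\psi}_{L^2}\big).
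\]
\end{lemma}

\begin{proof}
The exponents hidden in $\lp$ below do not depend on $C_1$. Suppose that the inequality fails for some $\psi$ of norm $1$. Put $\psi'=(\cK^*)^4\psi$, $\Psi=\cE^*\psi'$ and $u=u_{\psi'}$. Then
\[
\norm{\psi'-\psi}_\cH+\norm{\cC^*u(t_1)}_{L^2}\lp R^{-1}.
\]
By Lemma \ref{lem:smooth}, the norms of $\psi'$ in $\cX_3$ and of $\Psi$ in $\cX_4\cap C^\vartheta(I;C^1)$ are $\lp1$. By Lemma \ref{lem:avg}, so are $\norm{u(t)}_{H^2}$ and $\|\jap v^{\vartheta/2}u(t)\|_{L^2}$. Since $\|\p_\eta^2\varsigma(k,\cdot)\|_{L^1}\le CR$, the convolution kernel of $\varsigma(k,\cdot)$ has mass $O(R^{-1})$ outside $|v|\le R^2/2$. Therefore
\begin{equation}\label{sig}
\norm{\varsigma(\nabla)u(t_1)}_{L^2}\le\norm{\cC^*u(t_1)}_{L^2}+\norm{\mathbf 1_{|v|>R^2/2}\,u(t_1)}_{L^2}+CR^{-1}\norm{u(t_1)}_{L^2}\lp R^{-\vartheta}.
\end{equation}

Differentiating $Du=\Psi$ gives
\begin{equation}\label{jac}
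Du_v=-u_x,\qquad Du_x=\Psi_x-E_xu_v .
\end{equation}
Hence $D(u_xu_v)=-u_x^2-E_xu_v^2+\p_v(\Psi_xu)$. Multiply by $\chi(v/U)$, integrate, and let $U\to\infty$. The last term contributes $O(U^{-1/2})$, because $u\in L^2$. We obtain the Pestov identity
\[
\int_I\iint(u_x^2+E_xu_v^2)\,dx\,dv\,dt=-\iint u_xu_v\big|_{t=t_1}dx\,dv .
\]
Apply $(J_\theta)$ along each characteristic to $q=u_v$, for which $\dot q=-u_x$, and integrate over all characteristics. The result is
\[
\Lambda^{-1}\norm{u_x}^2_{L^2(I\times\T\times\R)}\le\sum_k\int_\R(\theta\eta^2-k\eta)\,|\hat u(t_1,k,\eta)|^2d\eta .
\]
The set where $\varsigma=1$ contributes $\lp R^{-\vartheta}$, by \eqref{sig} and the $H^2$ bound. The sets $|\eta|\le2/R$ and $\max(|k|,|\eta|)\ge R$ contribute $\lp R^{-1}$. At any remaining point $\theta=0$ and $k\eta\ge0$, so the integrand is nonpositive. With the first equation in \eqref{jac}, we conclude that $\norm{u_x}_{L^2}+\norm{u_v}_{L^2}\lp R^{-\vartheta/2}$.

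Test the second equation in \eqref{jac} against $\zeta(t,x)\chi(v)$, where $\zeta\in C^1(I\times\T)$ vanishes at $t_1$. This gives
\[
\Big|\iint\Psi_x\,\zeta\,dx\,dt\Big|\lp R^{-\vartheta/2}\norm\zeta_{C^1}.
\]
By mollifying $\Psi_x$ in time at scale $\ell=R^{-\vartheta/4}$ and cutting it off near $t_1$, we find $\zeta$ with $\norm\zeta_{C^1}\lp\ell^{-1}$ and $\norm{\zeta-\Psi_x}_{L^2}\lp\ell^{\vartheta/2}$. Hence $\norm{\Psi_x}_{L^2}^2\lp R^{-\vartheta^2/8}$.

Finally, $|(\Psi_x)_k|=|k|^{1-\gamma_0}|\psi'_k|$. Interpolating with $\norm{\psi'}_{L^2H^1}\lp1$, we get $\norm{\psi'}_\cH\lp R^{-c}$ for some $c=c(\vartheta,\gamma_0)>0$. Thus $1=\norm\psi_\cH\lp R^{-c}$, which is false if $C_1$ is large.
\end{proof}

Fix such an $R$. The lemma bounds from below the adjoint of
\[
\mathcal A(e,\gamma)=e-\cK e-\cG\cC\gamma .
\]
So $\mathcal A^*(\mathcal A\mathcal A^*)^{-1}$ is a right inverse of $\mathcal A$ with norm $\lp1$. With $g=\cC\gamma$, we have a linear map $S\mapsto(e,g)$ such that $e=S+\cG g+\cK e$. Applying Lemma \ref{lem:smooth} repeatedly to this equation gives, for each $j$,
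\begin{equation}\label{rinv}
\norm e_{\cX_j}+\norm g_j\lp\norm S_{\cX_j}.
\end{equation}

\subsection{The nonlinear problem}
\begin{proof}[Proof of Proposition \ref{prop:shadow}]
Let $\norm S_{\cX_{r+1}}$ be at most a large negative power of $\Lambda$, and let $(e,g)$ be as above. In the Lagrangian coordinates of $E$, the vector field $e\p_v$ has $C^{r+1}$ norm $\lp\norm S_{\cX_{r+1}}$, so its flow stays $C^{r+1}$-close to the identity. Hence \eqref{transp} holds for $D+e\p_v$ in the norms $\norm\cdot_j$, $j\le r+1$. Define $h$ and $h_2$ by
\[
(D+e\p_v)h=-e\,\p_vf,\quad h(t_1)=g;\qquad Dh_2=-e\,\p_vh,\quad h_2(t_1)=0,
\]
and put $\cQ(S)=E[h_2]$. Then $E[h]=\cK e+\cG g+\cQ(S)$. So $f+h$ solves \eqref{VP}, with field $E+e$, provided that
\begin{equation}\label{fix}
S=E[f]-E+\cQ(S).
\end{equation}

By \eqref{rinv}, $\norm h_{r+1}\lp\norm S_{\cX_{r+1}}$. For a second source $S'$ we have $(D+e\p_v)(h-h')=-(e-e')\p_v(f+h')$, so $\norm{h-h'}_r\lp\norm{S-S'}_{\cX_r}$. The equation for $h_2$ loses one derivative and $\cE$ regains it. Therefore
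\begin{align*}
\norm{\cQ(S)}_{\cX_{r+1}}&\lp\norm S^2_{\cX_{r+1}},\\
\norm{\cQ(S)-\cQ(S')}_{\cX_r}&\lp\big(\norm S_{\cX_{r+1}}+\norm{S'}_{\cX_{r+1}}\big)\norm{S-S'}_{\cX_r}.
\end{align*}
If $\delta\le\Lambda^{-C}$ with $C$ large, the Picard iterates for \eqref{fix} stay in the ball of radius $2\delta$ in $\cX_{r+1}$ and converge in $\cX_r$. The corresponding functions $f+h$ converge to a classical solution of \eqref{VP} with $\sup_I\norm h_r\lp\delta$. By uniqueness, it is the solution with data $f(t_1)+g$.
\end{proof}

\section{Accessibility of a prepared configuration}\label{sec:prep}
\begin{proof}[Proof of Proposition \ref{prop:prep}]
The profile of $f$ is transported by the vector field $E(t,z+tv)(\p_v-t\p_z)$, all of whose $C^j$ norms decay faster than any power of $t$. Its flow therefore has bounded derivatives, and $f(t)\circ\cT_t=F^\infty+O(t^{-\infty})$ in $\cB$ for some $F^\infty\ge0$. Fix $t_0\ge1$ with $\int_{t_0}^\infty t\norm{\p_xE}_{C^0}dt\le\frac12$. Since $q(t)^2\le t\int\dot q^2$, condition $(J_0)$ holds on $I=[t_0,L]$ with $\Lambda=L$, for all large $L$.

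Let $F^L$ be obtained from $F^\infty$ by the multiplier $\chi(2\eta/L)$, so that $F^L=F^\infty+O(L^{-\infty})$ in $\cB$. Let $\bar f$ solve $D\bar f=0$ on $I$, with the field $E$ of $f$ and with final profile
\[
\bar f(L)\circ\cT_L=F^L+\lambda\,\omega(v/U),\qquad \lambda=L^{-1}U^{-m}.
\]
Here $U$ is a power of $L$, to be chosen. The second term is there to preserve positivity. It is $O(L^{-1})$ in $\cB$, so $(I,E,\bar f)$ is tame with exponents independent of $U$, and $\bar f(t_0)\to f(t_0)$ in $\cB$.

We estimate the residual. We have $\bar f=f+\lambda\omega((v+u)/U)+O(L^{-\infty})$, where $Du=-E$ and $u(L)=0$. By \eqref{transp} and Lemma \ref{lem:avg}, $\norm u_{C^j}+\norm u_{H^j}\lp1$ for each $j$. Every $x$-derivative of positive order of $\omega((v+u)/U)$ is a sum of terms bounded by
\[
L^{C}\,U^{-1}\,|\p_x^iu|\,\jap{v/U}^{-m}.
\]
By the Cauchy--Schwarz inequality in $v$ and Sobolev embedding in $x$, the $v$-integral of such a term is $\lp U^{-1/2}$. For a given $r\ge2$ it follows that
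\[
\sup_I\norm{E[\bar f]-E}_{C^{r+1}}\le L^{C'}\lambda U^{-1/2}+O(L^{-\infty}),
\]
with $C'$ independent of $U$. Let $C$ be as in Proposition \ref{prop:shadow} and take $U=L^{2(C+C'+1)}$. That proposition gives a solution $f^1$ of \eqref{VP} with $\sup_I\|f^1-\bar f\|_r\le2\lambda/L$. Its profile at time $L$ is
\[
F^1(z,v)=F^L(z,v)+\lambda\omega(v/U)+g(z+Lv,v).
\]

Since $\hat g(k,\eta-kL)=0$ for $\eta/k\ge L$, the profile $F^1$ satisfies the third condition in \eqref{prep}. It satisfies the first for large $L$, because $\omega(v/U)\ge c\jap v^{-m}$, while $|g|\le2\lambda L^{-1}\jap v^{-m}$ and $F^L\ge-O(L^{-\infty})\jap v^{-m}$. Now fix $L$ and replace $F^1$ by
\[
\sum_{|k|<N}F^1_k(v)e^{ikz}+N^{-N}\omega(v)\cos Nz .
\]
This converges to $F^1$ in $\cB$ as $N\to\infty$, and satisfies all of \eqref{prep} for large $N$. Since $r$ was arbitrary, continuous dependence shows that $f(0)$ is a limit in $\cB$ of prepared data.

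To adjust the mass, use the symmetry $f\mapsto\mu f(\mu t,x,v/\mu)$ of \eqref{VP}. It multiplies the mass by $\mu^2$ and maps prepared solutions to prepared solutions. The required factors $\mu$ tend to $1$. These dilations are uniformly bounded on $\cB$, and the dilates of $f(0)$ converge to $f(0)$ in $\cB$ because $v\p_vf(0)\in\cB$. So the rescaled data still converge to $f(0)$.
\end{proof}

\section{The resonant model}\label{sec:model}
From now on $F$, $N$, $L$ and $a$ are fixed, and constants may depend on them. We write $A\prec A'$ if $A=O(T^\eps A')$ for every $\eps>0$. A quantity is \emph{negligible} if it is $O(T^{-n})$ for every $n$.

This section treats the leading-order problem. In it $w=Tv$ is an independent periodic variable and $v$ is a parameter. On the torus $\T^2$ with coordinates $(z,w)$, let $\jap{\cdot,\cdot}$ be the normalized $L^2$ product, linear in the first entry, and put
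\[
\{A,A'\}=\p_zA\,\p_wA'-\p_wA\,\p_zA',\qquad y=z+w,\qquad X=e^{iy},\qquad Z=e^{-iz}.
\]
The kick \eqref{kick} acts by the area-preserving map $\Omega(z,w)=(z-\kappa(y),w+\kappa(y))$, which fixes $y$. Write
\[
\p_zF=P+\overline P,\qquad P=\sum_{n=1}^N(-in)F_{-n}(v)Z^n .
\]

For $\alpha=(k,p)\in\Z^2$ with $k\ne0$, the mode $m_\alpha=e^{i(kz+pw)}$ of the profile contributes to the density near the critical time $\tau_\alpha T$, where $\tau_\alpha=p/k$. Let
\[
\Gamma=\{\alpha:0<\tau_\alpha\le2\},\qquad\Gamma^\circ=\{\alpha:0<\tau_\alpha<2\},\qquad |\alpha|=|k|+|p|,
\]
and let $\Gamma_+$ and $\Gamma^\circ_+$ be the subsets where $k>0$. We express each mode in the coordinates that the particles had before the kick:
\[
e_\alpha=m_\alpha\ \text{ if }\tau_\alpha\le1,\qquad e_\alpha=m_\alpha\circ\Omega\ \text{ if }\tau_\alpha\ge1 .
\]
The two definitions agree when $\tau_\alpha=1$. For $\alpha\in\Gamma_+$ put $j=p-k$ and $q=p-2j$. Since $m_\alpha=X^pZ^j$ and $e^{i\kappa}=B(X)X^{-2}$, we have
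\begin{equation}\label{basis}
e_\alpha=\begin{cases}X^pZ^j,& j\le0,\ p\ge1,\quad\ \tau_\alpha=p/(p-j),\\
X^qB(X)^jZ^j,& j\ge1,\ q\ge0,\quad\ \tau_\alpha=1+j/(j+q).\end{cases}
\end{equation}
These functions are orthonormal, and they are holomorphic in $|X|\le1$. The case $\tau_\alpha=2$ is the case $q=0$.

\begin{lemma}[No intermediate echoes]\label{lem:noecho}
For $\beta\in\Gamma$ let $G_\beta(v)=\jap{F,e_\beta}$. Then $G_\beta=0$ for $\beta\in\Gamma^\circ$, and $G_{(k,2k)}=a^{2|k|}F_{-k}$.
\end{lemma}

\begin{proof}
By conjugation we may assume $k>0$. Since $F$ does not depend on $w$, we may average $e_\beta$ in $w$. This amounts to setting $X=0$ in \eqref{basis}.
\end{proof}

A small extra kick in the mode $\alpha$ changes the density in a later mode $\beta$ by a multiple of $\jap{\{e_\alpha,F\},e_\beta}$. The next lemma shows that imposing this time ordering is the same as replacing $\p_zF$ by $P$.

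\begin{lemma}[Causality]\label{lem:causal}
Let $\alpha\in\Gamma^\circ$ and $\beta\in\Gamma_+$. Then $\jap{\{e_\alpha,F\},e_\beta}=0$ if $\alpha\notin\Gamma_+$ or if $\tau_\alpha=\tau_\beta$. If $\alpha\in\Gamma^\circ_+$, then
\[
\mathbf 1_{\tau_\alpha<\tau_\beta}\,\jap{\{e_\alpha,F\},e_\beta}=-\jap{P\p_we_\alpha,e_\beta}.
\]
\end{lemma}

\begin{proof}
We have $\{e_\alpha,F\}=-(P+\overline P)\p_we_\alpha$. If $\alpha\notin\Gamma_+$, this contains only negative powers of $X$, so it is orthogonal to $e_\beta$. For the rest we use the following claim. If $n\ge1$, $\alpha,\beta\in\Gamma_+$, and at least one of $\alpha,\beta$ lies in $\Gamma^\circ$, then
\begin{equation}\label{order}
\jap{Z^n\p_we_\alpha,e_\beta}\ne0\quad\Longrightarrow\quad\tau_\alpha<\tau_\beta .
\end{equation}
By the claim, $P$ contributes only when $\tau_\alpha<\tau_\beta$. Since $\p_w$ is antisymmetric and commutes with $Z$, it also shows that $\overline P$ contributes only when $\tau_\beta<\tau_\alpha$. The lemma follows.

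To prove \eqref{order}, use primes for the indices of $\beta$. The pairing vanishes unless $j'=j+n$. If $j'\le0$, it also forces $p'=p$, and then $\tau_\alpha<\tau_\beta$. If $j\le0<j'$, then $\tau_\alpha\le1<\tau_\beta$. If $j\ge1$, then $\p_we_\alpha=i(q+jXB'/B)e_\alpha$, and $XB'/B$ is real on the unit circle. So the complex conjugate of the pairing is the mean over the circle of
\[
-iX^{q'-q}\big(qB^n+jXB'B^{n-1}\big),
\]
which vanishes if $q'>q$. If $q'\le q$, then $q\ge1$ by hypothesis. Hence $q'/j'<q/j$, that is, $\tau_\alpha<\tau_\beta$.
\end{proof}

We now show that any small density can be cancelled by earlier kicks.

\begin{lemma}[Right inverse of the echo operator]\label{lem:inv}
Let $s_\beta(v)$, $\beta\in\Gamma_+$, depend on $T$ and vanish for $|\beta|>K$, where $K\prec1$. Suppose that each Schwartz seminorm of $s_\beta$ is $\prec1$, uniformly in $\beta$. Then there is $H=\sum_{\alpha\in\Gamma^\circ_+}h_\alpha(v)e_\alpha$ such that, for every $n$, each Schwartz seminorm of $|\alpha|^nh_\alpha$ is $\prec1$ uniformly in $\alpha$, and
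\[
\sup_{\beta\in\Gamma_+}\int_\R\big|\jap{P\p_wH,e_\beta}-s_\beta\big|\,dv\quad\text{is negligible.}
\]
\end{lemma}

\begin{proof}
We may assume that $K$ is an integer with $K\ge\log T$. Put $J=K^2$.

\emph{A function with the prescribed coefficients.} Let $e^*_\beta=e_\beta$ for $\beta\in\Gamma^\circ_+$. For $\tau_\beta=2$ let
\[
e^*_\beta=Z^j(B^j-a^{2j})/(1-a^{4j}).
\]
Then $\jap{e^*_\alpha,e_\beta}=\delta_{\alpha\beta}$, and every $e_\beta^*$ vanishes at $X=0$. So $\Sigma=\sum s_\beta e^*_\beta$ satisfies $\jap{\Sigma,e_\beta}=s_\beta$ and contains only positive powers of $X$. In particular $\p_w^{-1}\Sigma$ is defined. Its derivatives in $(z,w,v)$, multiplied by any power of $\jap v$, are $\prec1$.

\emph{Division by $P$.} The polynomial $P$ may vanish on $|Z|=1$, so we invert it only up to high powers of $Z$. The coefficients of $\jap v^mP$ are bounded with all their derivatives, and its leading coefficient is bounded below by \eqref{prep}. Fix $v_0$. Since there are at most $N$ roots, we can choose $\varrho\in[1-J^{-1},1]$ such that the annulus $\big||Z|-\varrho\big|\le c/J$ is at distance at least $c/J$ from the roots of $P(\cdot,v_0)$. On this annulus $\jap v^m|P|\gtrsim J^{-N}$ for all $|v-v_0|\le c'J^{-N}$. By Cauchy's estimates, the Laurent expansion $1/P=\sum c_n(v)Z^n$ there satisfies
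\[
|\p_v^lc_n|\le C_l\jap v^mJ^{N(l+1)}\varrho^{-n}e^{-c|n|/J}.
\]
Keep the terms with $n<J$, for which $\varrho^{-n}\le C$. Patch the resulting series by a partition of unity in $v$ at scale $J^{-N}$. We obtain a function $Q(z,v)$ whose derivatives are all $\prec\jap v^m$, and
\[
PQ=1+\sum_{J<n<J+N}r_n(v)Z^n,\qquad|r_n|\prec1 .
\]

\emph{Projection.} Let $H^1=Q\,\p_w^{-1}\Sigma$ and $h_\alpha=\jap{H^1,e_\alpha}$ for $\alpha\in\Gamma_+^\circ$. These are Fourier coefficients of $H^1$ or of $H^1\circ\Omega^{-1}$, so they obey the stated bounds. The function $H^1$ contains only positive powers of $X$. By \eqref{basis},
\[
H^1-H=\sum_{j\ge1}U_j(X)Z^j,
\]
where $U_j$ is orthogonal to $X^qB^j$ for all $q\ge1$. For $n\ge1$ and $q\ge0$, the function $\p_w(X^qB^{j+n})=iX(X^qB^{j+n})'$ equals $XB^j$ times a function holomorphic in the closed disc. It is therefore orthogonal to $U_j$. Integrating by parts, we get $\jap{P\p_w(H^1-H),e_\beta}=0$ for all $\beta\in\Gamma_+$. Thus
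\[
\jap{P\p_wH,e_\beta}-s_\beta=\sum_{J<n<J+N}\ \sum_{|\alpha|\le K}r_ns_\alpha\jap{Z^ne^*_\alpha,e_\beta}.
\]

\emph{The error.} Write $e^*_\alpha=u(X)Z^j$, where $|j|\le K$. A nonzero pairing in the last sum has $j'=j+n\ge J-K$, and it equals
\[
\frac1{2\pi i}\oint_{|X|=1}u(X)\,X^{-q'}B(X)^{-j'}\,\frac{dX}X .
\]
Move the contour to a fixed circle $|X|=\varrho'$ with $1<\varrho'<1/\sup|a|$. There $|u|\le C^K$. Also $|B|\ge1+c$ uniformly in $v$, since $|X-a|^2-|1-aX|^2=(1-a^2)(|X|^2-1)$. So the pairing is at most $C^K(1+c)^{K-K^2}$, which is negligible because $K\ge\log T$.
\end{proof}

\section{High-order approximate solution}\label{sec:approx}
We now prove Proposition \ref{prop:approx}. We repeatedly use the following diagonal argument. Suppose that a quantity depending on $T$ and on a cutoff $K$ is negligible when $K=T^\eps$, for every $\eps>0$. Then it is negligible for some $K=K(T)\prec1$: take $K=T^{1/n}$ on $[T_n,T_{n+1})$, with $T_n$ growing fast enough. The same argument treats countably many quantities at once.

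\subsection{Pulse trains}
For $\alpha=(k,p)$ put $\xi_\alpha=kt-pT$. A \emph{pulse train of order $b$} is a function
\[
u(t,x)=\sum_{\alpha\in\Gamma,\ |\alpha|\le K}u_\alpha(\xi_\alpha)e^{ikx},\qquad u_{-\alpha}(-\xi)=\overline{u_\alpha(\xi)},
\]
where $K\prec1$, $\operatorname{supp}u_\alpha\subset[-K,K]$, and $\max_\alpha\norm{u_\alpha}_{C^i}\prec T^{-b}$ for each $i$. We are free to enlarge $K$ as long as $K\prec1$.

The \emph{window} of $\alpha$ is the time interval $|\xi_\alpha|\le K$. Distinct values of $\tau_\alpha$ with $|\alpha|\le K$ differ by at least $K^{-2}$. So for large $T$ their windows are disjoint and are ordered like the $\tau_\alpha$. The windows with $\alpha\in\Gamma$ lie in
\[
I_T=[T^{1/2},2T+T^{1/2}].
\]
Among the indices with $k\neq0$ and $|\alpha|\le K$, no other window meets $I_T$.

To a family of functions $h_\alpha(v)$ with $h_{-\alpha}=\overline{h_\alpha}$ we associate the potential
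\begin{equation}\label{pot}
\phi(t,x)=\sum_\alpha\phi_\alpha(\xi_\alpha)e^{ikx},\quad\phi_\alpha=\frac{|k|}{2\pi T}\hat h_\alpha,\qquad\text{so that}\quad T\int_\R\phi_\alpha(\xi_\alpha)e^{iv\xi_\alpha}dt=h_\alpha(v).
\end{equation}
The \emph{lens} $\phi^0$ is the potential associated with $h_{(k,k)}=2a^{|k|}/k^2$, $k\ne0$. By \eqref{a} it is supported in $|t-T|\le\frac12$, and all its derivatives are $O(1/T)$. Its field $E^0=-\p_x\phi^0$ produces the kick \eqref{kick}:
\begin{equation}\label{lens}
\int_\R E^0(t,y+v(t-T))\,dt=\kappa(y,v)/T .
\end{equation}
A potential $\phi$ is \emph{admissible} if $\phi-\phi^0$ is a pulse train of order $2$ with indices in $\Gamma^\circ$. Given such a $\phi$, let $E=-\p_x\phi$, and let $f$ solve $Df=0$ on $[0,3T]$ with $f(0)=F$.

We lift this problem to $\T^2\times\R$ by setting $\phi^\sharp(t,z,w,v)=\sum\phi_\alpha(\xi_\alpha)e^{iv\xi_\alpha}m_\alpha$. Then $\phi^\sharp(t,z,Tv,v)=\phi(t,z+tv)$ and $t\p_z\phi^\sharp=(T\p_w+\p_v)\phi^\sharp$. It follows that $f(t,x,v)=f^\sharp(t,x-tv,Tv,v)$, where
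\begin{equation}\label{lift}
\p_tf^\sharp=T\{\phi^\sharp,f^\sharp\}+[\phi^\sharp,f^\sharp],\qquad f^\sharp(0)=F,
\end{equation}
and $[A,A']=\p_zA\,\p_vA'-\p_vA\,\p_zA'$. For lifted functions, $\norm\cdot_j$ includes derivatives in $w$.

In $L^1_tC^j$, the lift of the lens is $O(1/T)$, and the lift of a pulse train of order $b$ is $\prec T^{-b}$. So the vector field in \eqref{lift} is bounded in $L^1_tC^j$ for each $j$, uniformly in $T$. Its flow has uniformly bounded derivatives, and $\|f^\sharp(t)\|_j\le C_j$.

Let $\Omega_t$ be the characteristic flow of the model equation
\[
\p_tf^\flat=T\{\phi^{0\sharp},f^\flat\},\qquad f^\flat(0)=F,
\]
so that $f^\flat\circ\Omega_t=F$. This flow preserves $v$, $y$ and the bracket $\{\cdot,\cdot\}$. It is the identity for $t\le T-\frac12$, and by \eqref{lens} it equals $\Omega$ for $t\ge T+\frac12$. Hence
\begin{equation}\label{window}
m_\alpha\circ\Omega_t=e_\alpha\qquad\text{for $t$ in the window of }\alpha\in\Gamma,\ |\alpha|\le K .
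\end{equation}
The two vector fields differ by $\prec T^{-1}$ in $L^1_tC^j$. By Duhamel's formula,
\begin{equation}\label{model}
\sup_t\|f^\sharp-f^\flat\|_j\prec T^{-1}\qquad\text{for each }j .
\end{equation}

\subsection{The residual}
Let $f^\sharp_\alpha=\jap{f^\sharp,m_\alpha}$, and set $G_\alpha=0$ for $\alpha\notin\Gamma$. The density of $f$ is given by $\rho_k=\sum_p\int f^\sharp_\alpha e^{-iv\xi_\alpha}dv$. We define the residual of $\phi$ by
\[
S(t,x)=\sum_{k\ne0,\ p}S_\alpha(t)e^{ikx},\qquad S_\alpha(t)=\int_\R\big(f^\sharp_\alpha(t,v)-G_\alpha(v)\big)e^{-iv\xi_\alpha}dv-\frac{\phi_\alpha(\xi_\alpha)}{\widehat W(k)} .
\]
The terms $G_\alpha$ subtract the echo that we want to keep at time $2T$. By Lemma \ref{lem:noecho}, \eqref{a} and \eqref{prep}, we have $\hat G_{(k,2k)}(k(t-2T))=0$ for $t\le2T-L-1$. Therefore
\begin{equation}\label{resS}
E[f]-E=\cE S\qquad\text{for }t\le2T-L-1 .
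\end{equation}
The uniform bounds on $f^\sharp$ give
\begin{equation}\label{loc}
|S_\alpha(t)|\le C_n(1+|\alpha|+|\xi_\alpha|)^{-n}\qquad\text{for every }n .
\end{equation}
So, for a suitable $K\prec1$ and up to a negligible error, $S(t)$ is the sum of the terms with $|\alpha|\le K$ whose window contains $t$.

The next lemma adds regularity in time. This requires an argument, because $F$ decays only polynomially and fast particles oscillate rapidly in time.

\begin{lemma}\label{lem:shape}
If $\phi$ is admissible and $\sup_{I_T\times\T}|S|\prec T^{-b}$, then on $I_T\times\T$ the residual $S$ is a pulse train of order $b$ plus a uniformly negligible function.
\end{lemma}

\begin{proof}
Write $f=F(x-tv+u_1,\,v+u_2/T)$, where $Du_1=tE$, $Du_2=-TE$, and $u_1=u_2=0$ for small $t$. Let $u$ be either function and let $s=Du$. Below, $\p$ stands for any derivative in $(t,x)$, possibly of order zero. In both $L^1_tC^0$ and $L^\infty_tC^0$ we have $\p E=O(1/T)$ and $\p s=O(1)$. The commutators
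\[
[\p_t,D]=(TE_t)\,T^{-1}\p_v,\qquad[\p_x,D]=(TE_x)\,T^{-1}\p_v,\qquad[T^{-1}\p_v,D]=T^{-1}\p_x
\]
have coefficients that are bounded in $L^1(0,3T)$ together with their derivatives. Gronwall's inequality therefore gives $|\p\,\p_v^ju|\lesssim T^j$.

Let $U=T^\eps$. We claim that for all $n$, $j$ and $\p$,
\begin{equation}\label{fast}
|\p\,\p_v^ju|\lesssim1+T^jU^{-n}\qquad\text{on }|v|\ge U .
\end{equation}
This holds for $n=0$. Suppose it holds for $n$. The identity $\p_xu=(s-\p_tu-E\p_vu)/v$ gives it with $n+1$ for $\p_xu$, and hence for $u_{\ne}$. Since $E$ and $s$ have zero mean, the spatial mean $\bar u$ satisfies
\[
\p_t\bar u=-\frac1{2\pi}\int_\T E\,\p_vu_{\ne}\,dx .
\]
The bounds on $E$ then give \eqref{fast} with $n+1$ for $\bar u$. This proves the claim. Taking $n\ge j/\eps$, we see that every derivative of $u$ is bounded on $|v|\ge U$.

Consequently, for $n\ne0$ and $t\ge T^{1/2}$, repeated integration by parts in $v$ shows that
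\[
\int_\R\big(1-\chi(v/U)\big)\,F_n(v+u_2/T)\,e^{in(x+u_1)}\,e^{-intv}\,dv
\]
is negligible. By the diagonal argument this remains true for some $U\prec1$. Remove these integrals from the density, and let $S'$ be the resulting modification of $S$. Every $(t,x)$-derivative of $S'$ is $\prec1$. Indeed, a time derivative of what is left of a term with $n\neq0$ costs a factor $O(U)$, and the term with $n=0$ has bounded derivatives. Since $|S'|\prec T^{-b}$, interpolation shows that every derivative of $S'$ is $\prec T^{-b}$ on $I_T\times\T$.

Finally, for $\alpha\in\Gamma$ with $|\alpha|\le K$, put $u_\alpha(\xi)=\chi(\xi/K)\,S'_k\big((\xi+pT)/k\big)$. These coefficients define a pulse train of order $b$. By \eqref{loc} it differs from $S$ on $I_T$ by a negligible function.
\end{proof}

\subsection{Improvement of the residual}
\begin{lemma}\label{lem:iter}
For every integer $b\ge1$ there is an admissible $\phi$ with $\sup_{I_T\times\T}|S|\prec T^{-b}$.
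\end{lemma}

\begin{proof}
For $b=1$ take $\phi=\phi^0$. In the window of $\beta$, \eqref{window} gives $\jap{f^\flat,m_\beta}=\jap{F,e_\beta}=G_\beta$. So $|S_\beta|\prec T^{-1}$ by \eqref{model}.

Suppose that $\phi$ works for $b$. Let $u_\beta$ be the coefficients of the pulse train in Lemma \ref{lem:shape}, and define $s_\beta$ by $\hat s_\beta=u_\beta$. Applying Lemma \ref{lem:inv} to $T^bs_\beta$, we obtain $H=\sum_{\Gamma^\circ_+}h_\alpha e_\alpha$ of size $\prec T^{-b}$, with $\jap{P\p_wH,e_\beta}=s_\beta$ up to a negligible error. By the diagonal argument, we may discard the $h_\alpha$ with $|\alpha|>K$ and cut off $\hat h_\alpha$ to $[-K,K]$, for a larger $K\prec1$, at the cost of another negligible error. Put $h_{-\alpha}=\overline{h_\alpha}$, and let $\psi$ be the potential \eqref{pot} associated with this family. It is a pulse train of order $b+1$, so $\tilde\phi=\phi+\psi$ is admissible.

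The difference $d=\tilde f^\sharp-f^\sharp$ of the two lifted solutions satisfies $d(0)=0$ and
\[
\p_td=T\{\phi^\sharp,d\}+[\phi^\sharp,d]+T\{\psi^\sharp,\tilde f^\sharp\}+[\psi^\sharp,\tilde f^\sharp].
\]
Hence $\norm d_j\prec T^{-b}$ for each $j$. Using this and \eqref{model}, we can write
\[
\p_td=T\{\phi^{0\sharp},d\}+T\{\psi^\sharp,f^\flat\}+d_1,\qquad\int_0^{3T}\norm{d_1}_0dt\prec T^{-b-1}.
\]
Compose with $\Omega_t$, which preserves the bracket, and integrate. By \eqref{window},
\[
\norm{d\circ\Omega_t-\{H_t,F\}}_0\prec T^{-b-1},\qquad H_t=\sum_\alpha\Big(T\int_0^t\psi_\alpha(\xi_\alpha)e^{iv\xi_\alpha}dt'\Big)e_\alpha .
\]

Let $\beta\in\Gamma_+$ with $|\beta|\le K$, and let $t$ lie in its window. By \eqref{pot}, the coefficient of $e_\alpha$ in $H_t$ is $h_\alpha$ if $\tau_\alpha<\tau_\beta$, and it is $0$ if $\tau_\alpha>\tau_\beta$. Lemma \ref{lem:causal} then gives
\[
\jap{\{H_t,F\},e_\beta}=-\jap{P\p_wH,e_\beta}.
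\]
Since $\jap{d,m_\beta}=\jap{d\circ\Omega_t,e_\beta}$, we conclude that
\[
\Big|\int_\R\jap{d,m_\beta}e^{-iv\xi_\beta}dv+u_\beta(\xi_\beta)\Big|\prec T^{-b-1}.
\]
In this window $S_\beta(t)-u_\beta(\xi_\beta)$ is negligible, and $|\psi_\beta/\widehat W(k)|\prec T^{-b-1}$. So the new residual satisfies $|\tilde S_\beta(t)|\prec T^{-b-1}$. The indices with $k<0$ follow by conjugation, and all other terms are negligible by \eqref{loc} if $K\prec1$ is large enough.
\end{proof}

\subsection{Absence of conjugate points and conclusion}
\begin{proof}[Proof of Proposition \ref{prop:approx}]
Take $\phi$ from Lemma \ref{lem:iter} with $b=M+1$. For $t\le T^{1/2}$ we have $E=0$ and $f=F(x-tv,v)$. So $E[f]=E=0$ on $[L,T^{1/2}]$, by \eqref{prep}. On $I_T$, all $x$-derivatives of $S$ are bounded by \eqref{loc}, so interpolation gives $\norm S_{C^r}\prec T^{-M-1}$. With \eqref{resS} this proves \eqref{res}.

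After the lens, $f^\flat=F(z+\kappa(y),v)=F(-z-2w+\Theta(y),v)$. Substituting $z=x-tv$ and $w=Tv$, we obtain \eqref{final} from \eqref{model}.

The flow of $E$ is obtained by restricting the flow of \eqref{lift} to the invariant surface $w=Tv$ and composing with two shears of size $O(T)$. The lifted flow and $f^\sharp$ have bounded derivatives. So the family is tame, with exponents independent of $r$ and $M$.

It remains to verify $(J_1)$. From \eqref{kick} and \eqref{a},
\[
\p_y\kappa=\frac{2(1-a^2)}{|1-ae^{iy}|^2}-2\ge-2+4c
\]
for some fixed $c\in(0,\frac12)$. Let $q(t_0)=0$ and $A=\int_I\dot q^2dt$. Then $q^2\le2TA$ on $I$, and $|q(t)^2-q(T)^2|\le CT^{1/2}A$ for $|t-T|\le1$. For these times a characteristic has the form $x(t)=y+v(t-T)+O(1/T)$. Also $\int\norm{\p_x(E-E^0)}_{C^0}dt\prec T^{-2}$. So \eqref{lens} gives
\[
\int_I\p_xE(t,x(t))\,q^2dt=\frac{\p_y\kappa(y,v)}Tq(T)^2+O(T^{-1/2})A\ge-(1-2c)\frac{2q(T)^2}T-CT^{-1/2}A .
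\]
Both $[t_0,T]$ and $[T,t_1]$ have length at most $T$. Hence
\[
q(T)^2\le T\int_{t_0}^T\dot q^2dt,\qquad q(T)^2\le(1+c)\,T\int_T^{t_1}\dot q^2dt+(1+c^{-1})\,q(t_1)^2 .
\]
Adding these inequalities and using $(1-2c)(1+c)\le1-c$, we obtain
\[
\int_I\big(\dot q^2+\p_xE\,q^2\big)dt\ge(c-CT^{-1/2})A-CT^{-1}q(t_1)^2 .
\]
This implies $(J_1)$ for large $T$.
\end{proof}

By Proposition \ref{prop:end}, the proof of Theorem \ref{thm:main} is complete.

\section{Proof of Theorem \ref{thm:echo}}
For small $\delta>0$ put
\[
F=(1-c_0\delta)f^0+\delta\,\omega(v)(2+\cos z),
\]
with $c_0$ chosen so that $F$ and $f^0$ have the same mass. This is the profile of a prepared solution $f$ with $L=N=1$. Solving backwards from $t=1$, we have $\|f(t)-f^0\|_r\le C_r\delta$ on $[0,1]$. Duhamel's formula for the first mode gives
\[
\rho_1(0)=\tfrac12\delta\,\hat\omega(0)+O\Big(\sup_{[0,1]}|E_1|\Big)+O(\delta^2).
\]
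Since $|E_1|=|\rho_1|$ and $\hat\omega(0)>0$, there are $c_1>0$, independent of $\delta$, and $s\in[0,1]$ with $|\rho_1(s)|\ge3c_1\delta$.

Now $\rho_1(s)=\hat f(s,1,0)$ and $|f_1(s,v)|\le C\delta\jap v^{-m}$. So there is $c_2>0$, independent of $\delta$, such that $|\hat f(s,\pm1,\eta)|\ge2c_1\delta$ for $|\eta|\le c_2$. Apply Proposition \ref{prop:end} to $f$, with an integer $r\ge\sigma$, tolerance $\delta^2$, $s_0=1$ and return time $t_\star+s$. For small $\delta$, the perturbation $h=f^\star-f^0$ satisfies $\norm{h(0)}_r\le C\delta$ and
\[
|\hat h(t_\star,\pm1,\eta)|\ge c_1\delta\qquad\text{for }|\eta|\le c_2 .
\]
Since $m>3/2$, we have $\norm{\jap vh(0)}_{H^\sigma}\le C'\delta$, and we take $\delta=\eps/C'$. The value $\eta=0$ gives the lower bound on the field. The Fourier transform of $h(t_\star)\circ\cT_{t_\star}$ at $(1,\eta)$ is $\hat h(t_\star,1,\eta-t_\star)$, and integrating over $|\eta-t_\star|\le c_2$ gives the lower bound in $H^z$.\qed

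\end{document}
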